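\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\OO}{{\cal O}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\ord}{\mathop{\rm ord}\nolimits}
\newcommand{\lct}{\mathop{\rm lct}\nolimits}

\begin{document}

\begin{center}
\Large \bf Birational geometry of varieties fibered \\
into Fano double covers of arbitrary index
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.7cm}

\begin{quote}
\small We study fiber spaces $V/B$ whose fibers are Fano double
spaces, or double complete intersections of bounded degree, of any
fixed index and large dimension. If $V$ is sufficiently twisted
over $B$, then every Mori fiber space birational to $V$ is defined
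over $B$. For general double covers of $B\times\PP^n$ the condition
of twistedness is also necessary. The proof shows that the virtual
threshold of canonical adjunction of a movable linear system is
determined by its norm under the double cover.

Bibliography: 24 titles.
\end{quote}

\section*{Introduction}

A guiding principle of the theory of birational rigidity is that
the birational geometry of a sufficiently twisted Fano fiber space
reduces to that of its generic fiber. Pukhlikov [1,2] established
it for pencils of double covers of index 1. Here we prove it for
double covers of arbitrary index and large dimension. In index at
least 2 the generic fiber itself has infinitely many structures of
a Mori fiber space.\vspace{0.3cm}

{\bf 0.1. The varieties and the main result.} We work over $\CC$.
Let $B$ be a smooth projective variety, $X=\PP({\cal E})\to B$ a
$\PP^n$-bundle, and $H$, $L$ divisors on $X$ of degrees $1$, $l$ on
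the fibers. Let $Q\subset X$ be a smooth subvariety whose general
fiber over $B$ is a complete intersection, the degrees of its
equations adding up to $m$. The case $Q=X$, $m=0$ is allowed. Take
$W\in|2L|$ cutting out a smooth divisor on $Q$, and let
$$
\sigma\colon V\to Q
$$
be the double cover branched over this divisor, $\tau$ its
involution and $\pi\colon V\to B$ the projection. We assume that
$\mathop{\rm Pic}V\otimes\QQ$ is generated by $H$ and
$\mathop{\rm Pic}B$, and that
$$
r=n+1-m-l\geq 1.
$$
Thus $V/B$ is a Mori fiber space with fibers of index $r$. Put
$k=m+r=n+1-l$. Pullbacks of divisors are usually denoted by the
same letters.

{\bf Definition 0.1.} A hypersurface in $\PP^n$ is {\it $J$-regular}
if each of its points is the origin of an affine chart in which its
equation $w_1+w_2+\dots$, with $w_j$ homogeneous of degree $j$, has
the following property: the locus where $dw_2,\dots,dw_J$ are
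linearly dependent has codimension greater than $J^4$.

For fixed $J$ and large $n$ this fails only in codimension at least
$n^2/5$ (Lemma 1.1). So all fibers of a general $W$ are $J$-regular
if $\dim B<n^2/5$ and $|2L|$ restricts to the complete linear system
on each fiber of $X$.

{\bf Definition 0.2.} The fiber space $V/B$ is {\it twisted} if
there is a $\QQ$-divisor $A$ on $B$ such that $L-A$ is nef on $Q$
and $K_B+A$ is pseudoeffective.

{\bf Theorem 1.} {\it For every $k$ there are $J$ and $n_0$ with the
following property. Assume that $n\geq n_0$, all fibers of $W\to B$
are $J$-regular hypersurfaces, and $V/B$ is twisted. Then:

{\rm (i)} every Mori fiber space $Y\to S$ birational to $V$ is
defined over $B$, that is, the map $Y\dashrightarrow B$ factors
through $S$;

{\rm (ii)} every dominant map $f\colon V\dashrightarrow S$ with
irreducible uniruled general fiber factors through $Q$, and
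$\dim S\leq\dim B+r-1$. If $Q=X$ and equality holds, the general
fiber of $f$ is the preimage of a linear space $\PP^l$ in a fiber
of $X$;

{\rm (iii)} for every $Y\to S$ as in {\rm (i)}, the involution $\tau$
acts biregularly on the generic fiber;

{\rm (iv)} every birational map between two such varieties with
$r\geq 2$ is fiberwise and is an isomorphism on the generic fibers.}

In particular, if $\dim B>0$, then $V$ is not birational to a
terminal $\QQ$-factorial Fano variety of Picard number one. The
condition of twistedness is sharp in the following sense.

{\bf Corollary 0.1.} {\it Fix $r\geq 1$, and let $n$ be sufficiently
large in terms of $r$. Let $\dim B<n^2/5$ and let $A$ be a divisor on
$B$ with $|2A|$ free. Let $V$ be the double cover of $B\times\PP^n$
branched over a general member of $|2A+2(n+1-r)H|$, where $H$ is
pulled back from $\PP^n$. Then all Mori fiber spaces birational to
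$V$ are defined over $B$ if and only if $K_B+A$ is pseudoeffective.}

Theorem 1 follows from a statement about linear systems in which
twistedness is not assumed. Let $\Sigma$ be a movable linear system
on $V$. Its {\it norm} $\Sigma^\sigma$ is the movable system on $Q$
spanned by the divisors $\sigma_*D$, $D\in\Sigma$. Choose smooth
models $\wt Q\to Q$ and $\wt V\to V$ on which the strict transforms
of $\Sigma^\sigma$ and $\Sigma$ are free, such that $\tau$ acts on
$\wt V$ and $\wt V$ maps to $\wt Q$. Let $M$ be the class of $\Sigma$
on $\wt V$, and $M^\sigma$ one half of the class of $\Sigma^\sigma$
on $\wt Q$. The pullback of $M^\sigma$ is $\frac12(M+\tau M)$.

{\bf Theorem 2.} {\it For every $k$ there are $J$ and $n_0$ with the
following property. Assume that $n\geq n_0$ and all fibers of
$W\to B$ are $J$-regular. Let $A$ be a $\QQ$-divisor on $B$ with
$L-A$ nef on $Q$. Then for every $\Sigma$ and every rational $c>0$
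the following are equivalent:

{\rm (a)} $K_{\wt V}+cM$ is pseudoeffective over $B$;

{\rm (b)} $K_{\wt Q}+L+cM^\sigma$ is pseudoeffective over $B$;

{\rm (c)} $K_{\wt V}+cM-(K_B+A)$ is pseudoeffective.}

Here ``over $B$'' means on a very general fiber. Our proof gives no
explicit value of $n_0$. Since $k$ is fixed, it does not cover
double hypersurfaces for which both $m$ and $l$ are
large.\vspace{0.3cm}

{\bf 0.2. Earlier work.} The principle above goes back to Sarkisov's
theorem on conic bundles [3] and Pukhlikov's theorem on del Pezzo
fibrations [4]. For several classes of fibers of index 1 it has been
proved over bases of higher dimension [5--7]. The papers [5,6], on
double spaces of index 1, are the closest to ours. In all these
results the generic fiber has no rationally connected fibration of
its own. For pencils, in the notation of [1], our condition holds
whenever $a_W\geq 2$. Thus Theorem 1 extends [1, Corollary 3.3], in
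large dimension, to every index.

For $B$ a point, Pukhlikov described the rationally connected
fibrations on general double spaces and hypersurfaces of index 2
[8,9]. For double spaces of any fixed index and large dimension,
part (ii) contains the bound on the dimension of the base predicted
in [1, Conjecture 1.1]. The second half of that conjecture, that
equality forces a linear projection, has to be read as in (ii).
Indeed, for $r\geq 3$ the map
$((x_0:x_1),(x_2:\dots:x_r))$ to $\PP^1\times\PP^{r-2}$ has linear
fibers $\PP^l$ and is not equivalent to a projection.\vspace{0.3cm}

{\bf 0.3. The method.} As in the linear method of [1], only
properties of the fibers are used, but we do not classify maximal
singularities. Instead we run the minimal model program for the norm
of $\Sigma$ on $Q$, where the index is close to the dimension, and
lift the result to $V$. Two errors arise: one from the singularities
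of $W$ on the models of $Q$, and one from the difference between
$\Sigma$ and $\tau\Sigma$. In Sec. 1 and Sec. 2 we bound these
errors in terms of the log discrepancy. In Sec. 3 we establish a gap
for the two kinds of divisors for which these bounds do not suffice.
The theorems are proved in Sec. 4.

We write $a(v,Y,\Delta)$ for the log discrepancy of a divisorial
valuation $v$, and $a_Y(v)$ if $\Delta=0$. A general member of a
semiample $\QQ$-class is a small multiple of a general member of a
free linear system. We freely use the following results of [11] for
klt pairs with relatively big boundary: the minimal model program
with scaling ends with a good minimal model or a Mori fiber space;
pseudoeffective thresholds are rational; small $\QQ$-factorializations
exist, and a divisor of log discrepancy less than 1 can be extracted.
We also use the fact that $K_Z+(\dim Z+1)H$ is pseudoeffective if $Z$
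is smooth and projective and $H$ is a nef and big Cartier divisor.

\section{The branch divisor on varieties of high index}

{\bf 1.1. Regular hypersurfaces.}

{\bf Lemma 1.1.} {\it Fix $J\geq 2$. For large $n$ and $2l\geq J$, the
forms of degree $2l$ which do not define a $J$-regular hypersurface
lie in a set of codimension at least $n^2/5$.}

{\bf Proof.} Put $s=\lfloor n/2\rfloor$. Take $s$ independent vectors
in $\CC^n$ and make them the coordinate vectors $e_1,\dots,e_s$. The
entries of the matrices
$$
\left(\frac{\partial w_j}{\partial x_i}(e_h)\right)_{2\leq j\leq J,\ i>s},
\qquad h=1,\dots,s,
$$
are distinct coefficients of the forms $w_j$. So dependence of the
differentials at all these vectors imposes at least $s(n-s-J+2)$
conditions. A dependence locus of codimension at most $J^4$ contains
a family of independent $s$-tuples of codimension at most $sJ^4$.
Letting the origin vary in the standard charts, we get codimension
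at least $s(n-s-J+2-J^4)-n$. Q.E.D.\vspace{0.3cm}

{\bf 1.2. Subvarieties of complete intersections.}

{\bf Lemma 1.2.} {\it Let $G\subset\PP^n$ be a complete intersection
of forms $g_i$ of degrees $d_i$, and put $d=\sum d_i$. Let $Z$ be a
resolution of a subvariety of codimension $q$ in $G$. Suppose that
$(q+1)(d+1)\leq\nu\leq n$ and that the $dg_i$ are independent on $G$
outside a set of codimension greater than $\nu$ in $\PP^n$. Then}
$$
H^0(Z,K_Z+(n+1-d-q)H)\neq 0.
$$

{\bf Proof.} By Kawamata--Viehweg vanishing, for $j>0$ the sections of
$K+jH$ on a general member of $|H|$ extend to sections of
$K_Z+(j+1)H$. So we may cut by general hyperplanes and assume that
$n=\nu$ and $G$ is smooth. Put $\iota=\nu+1-d$,
${\cal N}=\bigoplus\OO_G(-d_i)$ and ${\cal V}=\OO_G(-1)^{\nu+1}$. By
the Euler sequence, $\Omega_G$ is a subbundle of
${\cal G}={\cal V}/{\cal N}$. Restriction of forms of degree
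$\dim Z$ gives a non-zero section of
$\Omega^q_G\otimes K_Z(\iota)$, hence of
$\Lambda^q{\cal G}\otimes K_Z(\iota)$. Consider the exact sequence of
bundles
$$
0\to S^q{\cal N}\to\dots\to{\cal N}\otimes\Lambda^{q-1}{\cal V}\to
\Lambda^q{\cal V}\to\Lambda^q{\cal G}\to 0.
$$
All terms except the last are sums of $\OO(-j)$ with
$j\leq q(d+1)<\iota$. After pulling back to $Z$ and tensoring with
$K_Z(\iota)$ they have no higher cohomology. So our section lifts to
$\Lambda^q{\cal V}\otimes K_Z(\iota)$, which is a sum of copies of
$K_Z(\iota-q)$. Q.E.D.\vspace{0.3cm}

{\bf 1.3. Log canonical centres.}

{\bf Definition 1.1.} A {\it $t$-pair} over a variety $T$ is a klt
pair $(Y,\Delta)$, with $\Delta$ an effective $\QQ$-divisor, together
with a projective morphism $\psi\colon Y\to\PP^n\times T$, generically
finite onto its image, such that $Y$ dominates $T$, $K_Y+\Delta$ is
$\psi$-nef, and $K_Y+\Delta+tH$ is not pseudoeffective over $T$.

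A $t$-pair is also a $t'$-pair for $t'<t$. Our statements are local
on $T$, so they apply to projective bundles as well. We may assume
that $T$ is affine and $Y$ is $\QQ$-factorial.

{\bf Lemma 1.3.} {\it Let $(Y,\Delta)$ be a $t$-pair. Let $\fa_i$ be
finitely many ideals on $\PP^n\times T$, where $\fa_i$ is generated
by forms of degree $d_i$ with coefficients in $\OO(T)$. Let $c_i>0$ be
rational, with $\sum c_id_i<t-1$. Suppose that some $\fa_i$ vanishes
on $Y$, or that $(Y,\Delta,\prod\fa_i^{c_i})$ is not klt. Then some
fiber $\PP^n\times\{u\}$ contains a subvariety $U$ of positive
dimension, on which at least one $\fa_i$ vanishes, such that
$$
K_{\wt U}+(t-\kappa)H,\qquad
\kappa=\sum_{\fa_i|_U=0}c_id_i,
$$
is not pseudoeffective on a resolution $\wt U$ of $U$.}

{\bf Proof.} If some $\fa_i$ vanishes on $Y$, take the image of a
component of a very general fiber. Otherwise decrease the $c_i$
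proportionally, so that the pair is log canonical but not klt. Choose
a closed point $p$ in the image of the non-klt locus. Let $P$ be the
intersection of this locus with $\psi^{-1}(p)$. It is projective, and
$H$ is trivial on it.

Since $K_Y+\Delta$ is $\psi$-nef, the bound on the length of extremal
rays shows that $K_Y+\Delta+t'H$ is nef over $T$ for $t'\gg 0$. Run
the $(K_Y+\Delta+tH)$-program over $T$ with scaling of $H$. It ends
with a Mori fiber space, and $H$ is positive on every contracted ray.
Let $f\colon Y'\to Y_0$ be the first contraction whose exceptional
locus meets $P$, say at $z$. (For the final contraction this locus is
the whole variety.) Then $Y'$ and $Y$ are isomorphic near $P$. Writing
primes for pushforwards, we have that $H'$ and
$-(K_{Y'}+\Delta'+tH')$ are $f$-ample. The fiber
$\Phi=f^{-1}(f(z))$ has positive dimension.

Add to our pair the largest power of the maximal ideal of $f(z)$ for
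which it stays log canonical at $z$. Let $Z$ be the minimal log
canonical centre at $z$ of the new pair. It lies in $\Phi$ and, near
$z$, in the old non-klt locus. Over an affine neighborhood of $f(z)$
we can replace the ideals by general $\QQ$-divisors. The divisor
replacing $\fa_i^{c_i}$ has class $c_id_iH'$, and the one coming from
$Y_0$ has class zero.

Suppose that $Z=\{z\}$. Slightly decrease all the coefficients and add
a small divisor through $z$, so that $z$ becomes an isolated non-klt
point. Then add, with coefficient 1, the transform of a hyperplane not
passing through $p$. It meets $\Phi$ and misses $z$. The non-klt locus
is now disconnected along $\Phi$, while the log canonical class is
still $f$-antiample because $\sum c_id_i+1<t$. This contradicts the
connectedness theorem [12, Theorem 17.4]. So $\dim Z>0$.

A curve in $Z$ through $z$ contracted by $\psi$ would lie in $P$ and
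have $H'$-degree zero, which is impossible. Hence $\psi$ is generically
finite on $Z$. Let $U$ be the closure of its image.

Discard the ideals which do not vanish on $U$. Then $Z$ remains a log
canonical centre, now of a pair whose class on $\Phi$ is
$K_{Y'}+\Delta'+\kappa H'$. By adjunction [13, Theorem 1.1], this class
restricts on the normalization of $Z$ to the sum of the canonical
class, an effective divisor and the pushforward of a nef divisor.
Consequently a general complete intersection curve $\gamma$ on the
normalization, lifted to a resolution $\wt Z$, satisfies
$$
K_{\wt Z}\cdot\gamma<-(t-\kappa)H'\cdot\gamma\leq-(t-\kappa)H\cdot\gamma,
$$
where $H$ is pulled back from $\PP^n$. So $K_{\wt Z}+(t-\kappa)H$ is
not pseudoeffective. The ramification formula gives the same for
$\wt U$. Q.E.D.\vspace{0.3cm}

{\bf 1.4. Hypertangent systems.} Fix an integer $\rho\geq 1$, a
rational number $0<\eps<\frac12$ and an integer $J>(2\rho+3)/\eps$.
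Let $n$ be large in terms of these. In the rest of this section
$W=\{F=0\}\subset\PP^n\times T$ is a family of $J$-regular
hypersurfaces. For $o\in\PP^n$ let $\fm_o$ be the ideal of
$\{o\}\times T$. The next proof combines Pukhlikov's hypertangent
systems [10] with a truncation argument in the style of [16].

{\bf Proposition 1.1.} {\it Let $(Y,\Delta)$ be a $t$-pair, $t>2$.

{\rm (i)} The pair $(Y,\Delta,\fm_o^{t-2})$ is klt for every $o$.

{\rm (ii)} If $t\geq n+1-\rho$, then $F$ does not vanish on $Y$ and
$(Y,\Delta+(1-\eps)W)$ is klt.}

{\bf Proof.} Part (i) is immediate from Lemma 1.3. For (ii) we may take
$t=n+1-\rho$. Fix $z\in Y$ over a point $(o,u_0)\in W$. In the chart
given by Definition 0.1 write $F=w_0+w_1+\dots$, with coefficients in
$\OO(T)$. After shrinking $T$, the condition on $w_2,\dots,w_J$ holds
at all $u\in T$.

For $\rho+2\leq j<J$ let $\fa_j$ be generated by the homogenizations,
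in degree $j$, of the polynomials
$$
x^I(w_0+\dots+w_i),\qquad 0\leq i\leq j,\quad |I|=j-i.
$$
Away from $o$, its zero set lies in $\{w_2=\dots=w_j=0\}$. Put
$s=t-2-\sum_{j=\rho+2}^{J-1}j>0$. We claim that
\begin{equation}\label{hyp}
\Big(Y,\ \Delta,\ \fm_o^s\prod_{j=\rho+2}^{J-1}\fa_j\Big)
\quad\mbox{is klt.}
\end{equation}
Otherwise take $U$ from Lemma 1.3. The ideal $\fm_o$ does not vanish
on $U$. Let $j$ be the largest index with $\fa_j|_U=0$, and put
$d=2+\dots+j<J^2$. Then
$$
t-\kappa\geq n+1-\rho-\sum_{i=\rho+2}^{j}i\geq n+1-d.
$$
So $K_{\wt U}+(n+1-d)H$ is not pseudoeffective. In particular $U$ has
codimension less than $d$ in $\PP^n$. This contradicts Lemma 1.2 for
$G=\{w_2=\dots=w_j=0\}$ and $\nu=J^4$, and proves (\ref{hyp}).

Put ${\mathfrak c}=(F)+\fm_o^J$. For a valuation $v$ centred over our
chart let $\mu=v({\mathfrak c})/J$. Then $v(\fm_o)\geq\mu$ and
$v(F)\geq J\mu$. Since $w_0+\dots+w_i\equiv F$ modulo $\fm_o^{i+1}$,
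we get $v(\fa_j)\geq(j+1)\mu$. By (\ref{hyp}),
$$
a(v,Y,\Delta)\geq\mu\Big(s+\sum_{j=\rho+2}^{J-1}(j+1)\Big)
=\mu\,(n+J-2\rho-3).
$$
Thus $\lct_z({\mathfrak c})\geq(n+J-2\rho-3)/J$, where thresholds are
taken on $(Y,\Delta)$.

The summation formula
${\cal J}((\fa+{\mathfrak b})^c)=\sum_{x+y=c}{\cal J}(\fa^x{\mathfrak b}^y)$
holds on this pair ([14], [15, Corollary 2]). It implies
$\lct_z(\fa+{\mathfrak b})\leq\lct_z(\fa)+\lct_z({\mathfrak b})$. As
$\fm_o$ has $n$ generators, $\lct_z(\fm_o^J)\leq n/J$. Therefore $F$ is
non-zero on $Y$ and
$$
\lct_z(F)\geq 1-\frac{2\rho+3}{J}>1-\eps.
$$
Q.E.D.

{\bf Corollary 1.1.} {\it Let $Z$ be smooth and dominate $T$, and let
$\psi\colon Z\to\PP^n\times T$ be projective and generically finite onto
its image. Let $\Delta=\Delta^+-\Delta^-$ be a $\QQ$-divisor with simple
normal crossings and coefficients less than $1$. Assume that
$K_Z+\Delta+(t+1)H\equiv_T0$, $t>2$, and that $\Delta^-$ is not big
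over $T$.

{\rm (i)} If a prime divisor $E\subset Z$ maps to a point of $T$, then
$\dim\psi(E)\geq t-2-a(E,Z,\Delta)$.

{\rm (ii)} If $t\geq n+1-\rho$, then $a(v,Z,\Delta)\geq(1-\eps)v(W)$
for all $v$.}

{\bf Proof.} The class $K_Z+\Delta^++tH\equiv_T\Delta^--H$ is not
pseudoeffective over $T$. So a minimal model $(Y,\Delta^+_Y)$ of
$(Z,\Delta^+)$ over $\PP^n\times T$ is a $t$-pair. Since $K_Z+\Delta$
is $\psi$-trivial,
$$
a(v,Z,\Delta)=a(v,Y,\Delta_Y)\geq a(v,Y,\Delta^+_Y).
$$
This gives (ii). For (i), let $z\in E$ be general, with image $o$, and
put $e=\dim\psi(E)$. Blow up, near $z$, the intersection of $E$ with
$e$ general hyperplanes through $o$. The resulting valuation has log
discrepancy $a(E,Z,\Delta)+e$ and value at least 1 on $\fm_o$. Now
apply Proposition 1.1(i). Q.E.D.

{\bf Corollary 1.2.} {\it Let $U\subset\PP^n$ be a subvariety such that
$K_{\wt U}+(n+1-\rho)H$ is not pseudoeffective. Then a $J$-regular
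hypersurface does not contain $U$ and cuts out a reduced divisor on its
normalization.}

{\bf Proof.} Apply Proposition 1.1(ii) to a minimal model of $\wt U$
over $\PP^n$. Q.E.D.

\section{The norm of a movable linear system}

{\bf 2.1. Set up.} In Sec. 3 we define a rational number
$\delta\in(0,1]$ and an integer $d$, both depending only on $k$. Put
$$
\eps=\delta/10,\qquad C=1+1/\eps,
$$
choose an integer $\rho\geq\max\{(C+1)k+1,\,2k+d+2\}$, and then choose
$J$ as in Sec. 1.4. From now on $n$ is large in terms of these numbers
and all fibers of $W$ are $J$-regular.

Suppose that (b) holds in Theorem 2. Since $K_Q+L=-rH$ on a general
fiber, there is a least $c$ for which it holds, and this $c$ is positive
and rational. Throughout Sec. 2 and Sec. 3 we take this value and put
$\Lambda=cM^\sigma$.

The class $L+\Lambda$ is semiample and big over $B$. So
$K_{\wt Q}+L+\Lambda$ has a good minimal model over $B$, which we may
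assume to be dominated by $\wt Q$. We get
\begin{equation}\label{zar}
K_{\wt Q}+L+\Lambda=P+N,
\end{equation}
where $N\geq 0$ is exceptional over the minimal model, and $P$ is pulled
back from that model and semiample over $B$. Let $\wt Q\to T$ be the
contraction over $B$ defined by $P$. Its fibers have positive dimension,
since $c$ is minimal. For a divisorial valuation $v$ of $\CC(Q)$, with
value group ${\mathbb Z}$, put
$$
a(v)=a_{\wt Q}(v)+v(N)\geq 1.
$$
This number does not change when $\wt Q$ is blown up further. On a
general fiber over $T$ we have
\begin{equation}\label{deg}
K_{\wt Q/Q}+\Lambda-N\sim_{\QQ}rH.
\end{equation}
Apply Corollary 1.1 over $T$, with $t=l-1$ and $\Delta=\Lambda-N$, where
$\Lambda$ is a general member. It gives
\begin{equation}\label{branch}
a(v)\geq(1-\eps)v(W).
\end{equation}

We call $v$ {\it split} if it has two extensions $E\neq\tau E$ to
$\CC(V)$. Then $v(W)$ is even. If $v(W)=0$, then $v$ is split exactly
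when a local equation $F$ of $W$ is a square in the residue field of
$v$. (Local equations are taken in trivializations of $2L$ induced by
those of $L$.)\vspace{0.3cm}

{\bf 2.2. Multiplicities along conjugate divisors.}

{\bf Proposition 2.1.} {\it If $v$ is split, with extensions $E$ and
$\tau E$, then}
$$
\frac c2\,|\ord_E\Sigma-\ord_{\tau E}\Sigma|\leq\eps\,a(v).
$$

{\bf Proof.} Let $\Delta$ be the reduced exceptional divisor of
$\wt Q\to Q$, which we may assume to have simple normal crossings. Let
$Y$ be a minimal model over $Q$ of the pair
$(\wt Q,\frac9{10}\Delta+C\Lambda)$, where $C\Lambda$ is a general member.

Take a general complete intersection curve $\gamma$ in a general fiber
over $T$ of the minimal model in (\ref{zar}). Then $N\cdot\gamma=0$ and
$H\cdot\gamma>0$. By (\ref{zar}), (\ref{deg}) and
$\Delta\leq K_{\wt Q/Q}$,
$$
\Big(K_{\wt Q}+\frac9{10}\Delta+C\Lambda+tH\Big)\cdot\gamma
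\leq(t-l+Cr)\,H\cdot\gamma.
$$
So the model $Y$ is a $t$-pair over $B$ for $t=l-Cr-1\geq n+1-\rho$.

{\bf Lemma 2.1.} {\it No prime divisor $G\subset Y$ exceptional over $Q$
is split.}

{\bf Proof.} By Proposition 1.1(ii), the pair
$(Y,\frac9{10}G+\frac9{10}W)$ is klt. In particular $G$ is not contained
in the pullback of $W$.

However, $G$ meets that pullback. Otherwise its image in $X$ would be
finite over $B$. After an \'etale base change, a branch of this image
would lie in a section, which we could make constant by a change of
coordinates. This contradicts Proposition 1.1(i).

Cut $Y$ down to a general surface meeting $G\cap W$ and take its minimal
resolution. The crepant boundary remains effective. Suppose that $F$ is
a square on $G$. Then at some point a branch of the strict transform of
$G$ meets the pullback of $W$ with multiplicity at least 2. If the branch
is singular, blowing up the point gives log discrepancy at most
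$2-3\cdot\frac9{10}<0$. If it is smooth, give weight 2 to its equation
and weight 1 to the other coordinate. This gives log discrepancy at most
$3-4\cdot\frac9{10}<0$. Both are impossible. Q.E.D. for the lemma.

Let $V_Y$ be the normalization of $Y$ in $\CC(V)$. Let $D\in\Sigma$ be
general (for the given $v$), with strict transform $D'$ on $V_Y$. By the
lemma, all divisors of $V_Y$ exceptional over $V$ are $\tau$-invariant.
Hence the pullback of $D-\tau D$ is exactly $D'-\tau D'$. The sum
$D'+\tau D'$ is pulled back from the $\QQ$-factorial variety $Y$. So $D'$
and $\tau D'$ are effective $\QQ$-Cartier divisors, and
\begin{equation}\label{mu}
\frac c2\,|\ord_E\Sigma-\ord_{\tau E}\Sigma|
\leq\frac c2\ord_E(D'+\tau D')=\frac c2\,v(\Sigma^\sigma_Y)=:\mu,
\end{equation}
where $\Sigma^\sigma_Y$ is the strict transform of the norm. Since our
pair on $Y$ is klt, $C\mu\leq a_Y(v)$.

Blow up $\wt Q$ so that $v$ is a divisor on it and $h\colon\wt Q\to Y$ is
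a morphism. As $P$ is nef over $Y$, the negativity lemma gives
$$
P\leq h^*h_*P\leq h^*h_*(K_{\wt Q}+L+\Lambda).
$$
Comparing coefficients along $v$, we obtain
$a(v)\geq a_Y(v)-\mu\geq(C-1)\mu$. Together with (\ref{mu}) this proves
Proposition 2.1.

\section{Divisors with small discrepancy}

{\bf 3.1. The gap.} The aim of this section is the following claim.

{\bf Proposition 3.1.} {\it {\rm (i)} If $v(W)=2$, then
$a(v)\geq 2+\delta/4$.

{\rm (ii)} If $v$ is exceptional over $Q$ and split, and $v(W)=0$, then
$a(v)\geq 1+\delta/4$.}

We use four theorems of Birkar. In (B1)--(B3), $Y\to T$ is a contraction,
$(Y,\Theta)$ is a $\QQ$-factorial $\frac12$-lc pair of bounded dimension,
$K_Y+\Theta\sim_{\QQ,T}0$, and $\Theta$ is big over $T$.

(B1) If $T$ is a point, then $Y$ belongs to a bounded family [18].

(B2) If $T$ is a point, $\Gamma\geq 0$ and $-K_Y-\Gamma$ is
pseudoeffective, then the log canonical threshold of $\Gamma$ on
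$(Y,\Theta)$ is bounded away from zero. This is the theorem of [18] on
divisors of bounded degree, combined with (B1).

(B3) If $T$ is a curve, the log canonical threshold of any fiber on
$(Y,\Theta)$ is bounded away from zero [19, Theorem 1.1].

(B4) Let $(Y,\Delta)$ be a log canonical pair of bounded dimension, with
coefficients in a fixed finite set of rational numbers. Suppose that $Y$
is of Fano type over $T$ and $-(K_Y+\Delta)$ is nef over $T$. Then over a
neighborhood of any point of $T$ there is $\Delta'\geq\Delta$ such that
$(Y,\Delta')$ is log canonical and $p(K_Y+\Delta')\sim 0$, with $p$
bounded [17, Theorems 1.7 and 1.8].

The constants depend on the dimension, so these theorems will be applied
only to linear sections whose dimension is bounded in terms of
$k$.\vspace{0.3cm}

{\bf 3.2. Reduction to a point or a curve.} Realize $v$ as a divisor on
$\wt Q$. We replace $\wt Q\to T$ by a contraction $Z\to T$ with $Z$ smooth
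and $\dim T\leq 1$, and define a $\QQ$-divisor $\Gamma$ and a number
$\kappa$.

{\it The horizontal case: $v$ dominates $T$.} Let $Z$ be a very general
fiber and replace $T$ by a point. Put
$$
\Gamma=(K_{\wt Q/Q}+\Lambda-N)|_Z,\qquad\kappa=r,
$$
where $\Lambda$ is a general member. Replace $v$ by a component of its
restriction to $Z$. Then
\begin{equation}\label{hor}
v(\Gamma)=a_Q(v)-a(v),
\end{equation}
where $a_Q(v)$ refers to the original valuation.

{\it The vertical case.} Blow up $T$ and $\wt Q$ so that $v$ dominates a
divisor on $T$. Replace $T$ by a very general complete intersection curve,
localized near a point $0$ of this divisor, and let $Z$ be its preimage.
Replace $v$ by a component of its restriction. Let $\Gamma$ be the fiber
over $0$ and put $\kappa=0$. Then $v(\Gamma)\geq 1$.

These restrictions preserve $a(v)$, $v(W)$ and the property that $F$ is a
square on $v$. In the vertical case we make one more change. Take a good
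minimal model of $K_Z+lH+\Lambda$ over $T$ and blow up $Z$ to dominate it.
The exceptional part $N'$ agrees with $N$ on the generic fiber, and
$N-N'\sim_{\QQ,T}0$. Near $0$ the difference is therefore a multiple of
$\Gamma$. The multiple is non-negative, since $N'$ omits a component of
$\Gamma$. We replace $N$ by $N'$. This does not increase $a(v)$, so it
suffices to prove the proposition after the change.

In both cases $Z$ maps to $\PP^n\times T$, birationally onto its image, and
\begin{equation}\label{red}
K_Z+lH+\Lambda\sim_{\QQ,T}N,\qquad
\Gamma\sim_{\QQ,T}\kappa H,\qquad\Gamma+N\geq 0,\qquad\kappa\leq k,
\end{equation}
where $N\geq 0$ is exceptional for a birational morphism $Z\to Y$ over $T$
onto a normal variety. We may assume that all the divisors involved have
simple normal crossings. Since $N$ is not big over $T$, the fibers have
dimension at least $l-1$.\vspace{0.3cm}

{\bf 3.3. Linear sections.} Cut $Z$ by $s=l-k-6$ general hyperplanes. We
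get a smooth variety $Z_1$, mapping birationally onto its image in
$\PP^\nu\times T$, where $\nu=2k+5$. Its general fiber is irreducible, and
$$
K_{Z_1}+(k+6)H+\Lambda\sim_{\QQ,T}N|_{Z_1}.
$$
The image $Y_1$ of $Z_1$ in $Y$ is normal, and $N|_{Z_1}$ is exceptional
over it. It is enough to check this for one hyperplane section $Z'$. If
$\Theta$ is a general member of $(l-1)H+\Lambda$, then $(Z,Z'+\Theta-N)$
is the crepant pullback of a plt pair on $Y$. So the image of $Z'$ is
normal. The different on it is effective and equals the pushforward of
$(\Theta-N)|_{Z'}$, which proves the assertion.

Replace $Y_1$ by a small $\QQ$-factorialization, blowing up $Z_1$ when
necessary. Let $\Theta$ now be the pushforward of a general member of
$(k+6)H+\Lambda$. The pair $(Y_1,\Theta)$ satisfies the assumptions of
Sec. 3.1, and its relative dimension is at most $\nu$. The pushforward
$\Gamma_1$ of $\Gamma|_{Z_1}$ is effective. As $\Gamma$ is nef over $T$,
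its restriction is at most the pullback of $\Gamma_1$. By (B2) and (B3)
there is a rational $\delta\in(0,1]$, depending only on $k$, such that
\begin{equation}\label{bir}
(Y_1,\Theta+2\delta\Gamma_1)\quad\mbox{is log canonical.}
\end{equation}
This is the definition of $\delta$. On $Z$ put
$\Delta_x=\Lambda-N+x\Gamma$, where $\Lambda$ is a general member.

{\bf Lemma 3.1.} {\it All coefficients of $\Delta_\delta$ are less
than $1$.}

{\bf Proof.} We have $K_Z+\Delta_x+(l-x\kappa)H\equiv_T0$, and the negative
part of $\Delta_x$ is supported on $N$. So Corollary 1.1 applies, with
$t\geq l-k-1$, whenever $x\leq 1$ and the coefficients are less than 1.

Suppose that a coefficient first reaches 1 at $x_0\leq\delta$, along a
component $G$ of $\Gamma$. Corollary 1.1(i), for $x$ slightly less than
$x_0$, shows that the image of $G$ in $\PP^n$ has dimension at least
$l-k-3>s$. So $G$ meets $Z_1$. Along $G\cap Z_1$ the coefficient of
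$-N+2\delta\Gamma$ is greater than 1, contrary to (\ref{bir}). Q.E.D.

{\bf Proof of Proposition 3.1(i).} Corollary 1.1(ii) for $\Delta_\delta$
gives
$$
a(v)\geq 2(1-\eps)+\delta\,v(\Gamma).
$$
We may assume that $a(v)\leq 5/2$. Since $W\cap Q$ is smooth and
$v(W)=2$, we have $a_Q(v)\geq 3$. Hence $v(\Gamma)\geq\frac12$, by
(\ref{hor}) in the horizontal case and trivially in the vertical one. So
$a(v)\geq 2-2\eps+\delta/2\geq 2+\delta/4$. Q.E.D.\vspace{0.3cm}

{\bf 3.4. Split divisors.} Let us prove part (ii). The use of a complement
together with a bounded toroidal model follows the strategy of [19].

Assume that $a(v)<1+\delta/4$. Since $a_Q(v)\geq 2$, in both cases
$v(\Gamma)\geq 1-\delta/4$. Therefore
$$
a(v,Z,\Delta_\delta)=a(v)-\delta\,v(\Gamma)\leq 1-\delta/2.
$$
By Corollary 1.1(i), the centre $U\subset\PP^n$ of $v$ satisfies
\begin{equation}\label{large}
\dim U\geq l-k-3=n-2k-2.
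\end{equation}
So $v$ restricts to a divisor on $Z_1$. Let $E_1$ be one of its components.
Its image is the general linear section $U_1=U\cap\PP^\nu$, and $F$ is a
non-zero square on $E_1$.

{\bf Lemma 3.2.} {\it After shrinking $T$, there is a log canonical pair
$(Y_1,\Theta^+)$ with $a(E_1,Y_1,\Theta^+)<1$ and
$p(K_{Y_1}+\Theta^+)\sim 0$, where $p$ depends only on $k$.}

{\bf Proof.} Add a general member of $(k+6-\delta\kappa)H$ to
$\Delta_\delta|_{Z_1}$ and push forward to $Y_1$. We get a klt pair with
relatively big boundary and relatively trivial log canonical class, for
which $E_1$ has log discrepancy at most $1-\delta/2$. Extract $E_1$ if it
is exceptional. The resulting variety is of Fano type over $T$, and on it
$-(K+\frac\delta2E_1)$ is $\QQ$-linearly equivalent over $T$ to an
effective divisor. Run the minimal model program for this class and apply
(B4) on the final model. By the negativity lemma, the crepant pullback of
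the complement has boundary at least $\frac\delta2E_1$. Push it forward to
$Y_1$. Q.E.D.

{\bf Lemma 3.3.} {\it There is an integer $d$, depending only on $k$, such
that $\deg U_1\leq d$ and the following holds. Outside some hypersurface of
degree at most $d$, not containing $U_1$, the variety $U_1$ is smooth and
the divisor of $F$ on it has even coefficients.}

{\bf Proof.} Let $\Omega$ be a rational $p$-canonical form with divisor
$-p\Theta^+$ on $Y_1$. Let $\bar Z\subset\PP^\nu_{\CC(T)}$ be the image of
the generic fiber of $Z_1$, and $e$ its dimension. By (B1), the volume of
$-K_{Y_1}$ on a general fiber is bounded. Since $-K_{Y_1}-H$ is
pseudoeffective there, the degree $H^e$ of $\bar Z$ is bounded.

Let $R$ be the reduced divisor on a general fiber of $Z_1$ formed by the
divisors exceptional over $Y_1$ and the components of $\Theta^+$. Put
$H_1=2(2e+1)H$. By [20, Lemma 3.2], on this fiber
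$$
R\cdot H_1^{e-1}\leq 2^e\mathop{\rm vol}(K+R+H_1)
\leq 2^e\mathop{\rm vol}\big(-(p+4e+2)K_{Y_1}\big).
$$
So the zeros and poles of $\Omega$ on the smooth part of $\bar Z$ have
support of bounded degree. Hence there is a form $g$ of bounded degree over
$\CC(T)$, not vanishing on $\bar Z$, such that $\bar Z\setminus\{g=0\}$ is
smooth and $\Omega$ is invertible on it.

The pairs $(\bar Z,g)$ are $\CC(T)$-points of a scheme of finite type which
depends only on $k$. Apply weak toroidalization [21, Theorem 1.1] to the
universal family, and use Noetherian induction. We obtain finitely many
toroidal morphisms ${\cal Z}\to{\cal P}$ of smooth projective varieties,
with morphisms ${\cal Z}\to\PP^\nu$, with the following property. Every
$(\bar Z,g)$ corresponds to a $\CC(T)$-point in the interior of some
${\cal P}$, over which the interior of ${\cal Z}$ maps isomorphically onto
a dense open subset of $\bar Z\setminus\{g=0\}$. By a {\it stratum} we mean
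a connected component of the intersection of an open toroidal stratum of
${\cal Z}$ with a closed fiber over ${\cal P}$. The strata, with their maps
to $\PP^\nu$, form a bounded family of smooth varieties.

Extend our point to a morphism $T\to{\cal P}$. Let $Z_2$ be the
normalization of the main component of ${\cal Z}\times_{\cal P}T$. If $T$
is a curve, shrink it so that $T\setminus\{0\}$ maps to the interior, and
give it the log structure of the point $0$. Then $Z_2$ is the fine
saturated fiber product, so it is log smooth over $T$ and hence toroidal
[22]. Let $D_2$ be its reduced boundary, which contains the fiber over $0$
if $T$ is a curve.

After shrinking $T$, the divisor $-\frac1p\mathop{\rm div}\Omega$ on $Z_2$
is supported on $D_2$. Its coefficients are at most 1 by Lemma 3.2. Thus
$$
0\leq a(E_1,Z_2,D_2)\leq a(E_1,Y_1,\Theta^+)<1.
$$
Since $K_{Z_2}+D_2$ is Cartier, $a(E_1,Z_2,D_2)=0$. In other words, $E_1$
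is a toroidal divisor. Its open part $E_1^\circ$ maps to a stratum $S$.
\'Etale locally along $S$ this map is pulled back from a surjective
homomorphism of tori, so it is smooth and surjective. As $F$ is a square on
$E_1^\circ$, its divisor on $S$ has even coefficients.

The stratum $S$ dominates $U_1$. Because the strata form a bounded family,
$\deg U_1$ is bounded. For the same reason, outside a hypersurface of
bounded degree $U_1$ is smooth and $S\to U_1$ is smooth and surjective. The
divisor of $F$ is even there. Q.E.D. for the lemma.

This defines $d$. The variety $U$ has the same degree as $U_1$. The genus of
its general curve section is at most $(\deg U-1)(\deg U-2)/2$. It follows
that $K_{\wt U}+(\dim U+1-d)H$ has negative degree on this curve. By
(\ref{large}), $\dim U+1-d\geq n+1-\rho$. So Corollary 1.2 shows that $F$
cuts out a reduced divisor on the normalization of $U$, and hence on that
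of $U_1$. By Lemma 3.3 this divisor is supported on a hypersurface section
of degree at most $d$. Comparing degrees gives $2l\leq d$, which is false
for large $n$. Q.E.D. for Proposition 3.1.

\section{Proofs of the main results}

{\bf 4.1. Proof of Theorem 2.} Clearly (c) implies (a). If (a) holds, then
\begin{equation}\label{avg}
K_{\wt V}+\frac c2(M+\tau M)\quad\mbox{is pseudoeffective over }B.
\end{equation}
Push this class forward to the normalization of $\wt Q$ in $\CC(V)$. The
branch divisor of that double cover is at most the pullback of $W$. So
(\ref{avg}) implies (b).

Assume (b). Since $M$ is nef, it is enough to prove (c) for the minimal
$c$, so we use the notation of Sec. 2. We need weak positivity in the
following form (see [23]): for a fibration of smooth projective varieties,
the sum of the relative canonical class and a nef class is pseudoeffective
if it is so on a very general fiber. As $L-A+\Lambda$ is nef, the class
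$P+N-(K_B+A)$ is pseudoeffective. Pushing it forward to the minimal model
and pulling back, we see that $P-(K_B+A)$ is pseudoeffective. It remains to
show that $K_{\wt V}+cM-P$ is numerically equivalent to an effective
divisor.

For a prime divisor $E\subset\wt V$, write the restriction of $\ord_E$ to
$\CC(Q)$ as $ev$, and put $w=v(W)$. Here $e=2$ if $w$ is odd and $e=1$ if
$w$ is even. We have $K_V=K_Q+L$ and
$$
a_V(E)=e\Big(a_Q(v)-\frac w2\Big),\qquad
\ord_E(K_{\wt Q/Q}-N)=e\,(a_Q(v)-a(v)).
$$
Also $\tau$ acts trivially on $\mathop{\rm Pic}V\otimes\QQ$. Therefore
$K_{\wt V}+cM-P\equiv\sum b(E)E$, where
$$
b(E)=e\Big(a(v)-\frac w2\Big)-1-\theta(E),\qquad
\theta(E)=\frac c2(\ord_E\Sigma-\ord_{\tau E}\Sigma).
$$
Note that $\theta(E)=0$ unless $v$ is split and exceptional over $Q$. By
Proposition 2.1 we always have $\theta(E)\leq\eps\,a(v)$. Let us check that
$b(E)\geq 0$, recalling that $\eps=\delta/10\leq 1/10$.

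1) $w$ is odd. Then $b(E)=2a(v)-w-1$. For $w=1$ use $a(v)\geq 1$. For
$w\geq 3$ use (\ref{branch}).

2) $w=0$. If $\theta(E)=0$, use $a(v)\geq 1$. Otherwise Proposition 3.1(ii)
gives $b(E)\geq(1-\eps)(1+\delta/4)-1\geq 0$.

3) $w=2$. Proposition 3.1(i) gives $b(E)\geq(1-\eps)(2+\delta/4)-2\geq 0$.

4) $w\geq 4$ is even. By (\ref{branch}),
$b(E)\geq(1-\eps)^2w-w/2-1\geq 0$.

Q.E.D. for Theorem 2.\vspace{0.3cm}

{\bf 4.2. Proof of Theorem 1.} Since $K_B+A$ is pseudoeffective, the
conditions of Theorem 2 are now equivalent to pseudoeffectivity of
$K_{\wt V}+cM$. The theorem applies to the pullback of any ample
$\QQ$-divisor on any birational model of $V$.

(i) Let $\varphi\colon Y\to S$ be the Mori fiber space, so that $Y$ is
terminal and $\QQ$-factorial. We may assume that $h\colon\wt V\to Y$ is a
morphism. Choose an ample divisor $G$ on $S$ with $-K_Y+\varphi^*G$ ample.
Let $R$ be the pullback to $\wt V$ of an ample divisor on $B$. For small
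rational $\eta>0$ the class $-K_Y+\varphi^*G-\eta h_*R$ is ample. Let $M$
be its pullback. As $Y$ is terminal, for small $\eta$ we have
$$
K_{\wt V}+M+\eta R=h^*\varphi^*G+N_\eta
$$
with $N_\eta$ effective and $h$-exceptional. So $K_{\wt V}+M$ is
pseudoeffective over $B$, and hence pseudoeffective. On a general complete
intersection curve $\gamma$ in a general fiber of $\varphi$ it has degree
$-\eta R\cdot\gamma$. Thus $R\cdot\gamma=0$, and the fiber maps to a point
of $B$.

(ii) Let $\Sigma$ be the pullback under $f$ of a very ample system. Since the
fibers are uniruled, $K_{\wt V}+cM$ is not pseudoeffective for any $c$. So
(b) fails for all $c$.

Let $Z$ be a very general fiber of the contraction of $\wt Q$ over $B$
defined by $M^\sigma$. If $K_Z+lH$ were pseudoeffective, it would be
$\QQ$-effective by [11], and (b) would hold for $c\gg 0$. So $K_Z+lH$ is not
pseudoeffective, and $\dim Z\geq l$. By Corollary 1.2, $F$ is not a square on
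$Z$. Hence the preimage of $Z$ in $\wt V$ is irreducible. The class
$M+\tau M$ is trivial on it, so $M$ is trivial on it and $f$ is constant on
it. These preimages are $\tau$-invariant and sweep out $V$. Therefore
$f\circ\tau=f$.

Let $q$ be the codimension of the image of $Z$ in the fiber of $Q$ containing
it. Then $q<k$, and this fiber is a smooth complete intersection. By Lemma
1.2, $K_Z+(l+r-q)H$ is effective. So $q\leq r-1$, which gives the bound on
$\dim S$.

If $Q=X$ and equality holds, then $\dim Z=l$ and the fiber of $f$ is the
preimage of $Z$. We have $H^0(Z,K_Z+lH)=0$. By Kawamata--Viehweg vanishing,
$H^0(\gamma,K_\gamma+H)=0$ for a general curve section $\gamma$ of $Z$. By
Riemann--Roch, $\gamma$ has degree 1. So the image of $Z$ is linear.

(iii) In the notation of (i), take $\eta=0$. Then
$K_{\wt V}+M=h^*\varphi^*G+N_0$, and $N_0$ contains every $h$-exceptional
divisor. For $c<1$ the class $K_{\wt V}+cM$ is not pseudoeffective. So (b)
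fails, and with it (\ref{avg}). It follows that the sum of the
pseudoeffective classes $K_{\wt V}+M$ and $K_{\wt V}+\tau M$ is not big. By
[24], a non-zero movable curve class $\gamma$ is orthogonal to both. It is
then orthogonal to $h^*\varphi^*G$ and to all components of $N_0$ and
$\tau N_0$.

A prime divisor $D\subset Y$ dominating $S$ is $\varphi$-ample. So its strict
transform has positive degree on $\gamma$ and is not a component of
$\tau N_0$. Thus $\tau$ does not contract $D$. By (ii), $\tau$ acts over $S$.
Hence it is an isomorphism in codimension one on the generic fiber. That
fiber is a Fano variety, so $\tau$ acts on it biregularly.

(iv) Identify the function fields of $V$ and $V'$. Applying (i) in both
directions gives $\CC(B)=\CC(B')$. A general pencil of hyperplane sections of
the generic fiber of $V'$ has Fano members, because the index is at least 2.
By (ii), the functions defining these pencils lie in $\CC(Q)$. So
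$\CC(Q')\subset\CC(Q)$, and the two fields coincide since both have index 2.

We obtain a birational map between the generic fibers of $Q$ and $Q'$. On
these fibers the branch divisors are smooth, irreducible and of general type.
So they are not contracted and correspond to each other. The generic fibers
with these divisors are canonical pairs, and their log canonical classes are
ample because $l>r$. The map identifies their log canonical rings, so it is an
isomorphism. It lifts to the double covers. Q.E.D. for Theorem
1.\vspace{0.3cm}

{\bf 4.3. Proof of Corollary 0.1.} By Bertini's theorem and Lemma 1.1, $W$ is
smooth and all its fibers are $J$-regular. In particular they are reduced, so
all fibers of $\pi$ are integral. The assumption on $\mathop{\rm Pic}V$ then
follows from the Lefschetz theorem for the generic fiber. If $K_B+A$ is
pseudoeffective, Theorem 1(i) applies, because $L-A=lH$ is nef.

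Suppose that $K_B+A$ is not pseudoeffective. A general fiber of $V\to\PP^n$
is a double cover of $B$ whose canonical class is the pullback of $K_B+A$. So
the minimal model program for $V$ over $\PP^n$ ends with a Mori fiber space.
Its general fiber maps to a point of $\PP^n$, and therefore does not map to a
point of $B$. Q.E.D.

\section*{References}
{\small\parindent=0pt\parskip=0.15cm

1. Pukhlikov A.V., Birationally rigid varieties with a pencil of Fano double
covers. III. Sbornik: Mathematics {\bf 197} (2006), no. 3.

2. Pukhlikov A.V., Birationally rigid varieties with a pencil of Fano double
covers. I, II. Sbornik: Mathematics {\bf 195} (2004), 1039--1071 and
1665--1702.

3. Sarkisov V.G., On conic bundle structures. Math. USSR Izv. {\bf 20}, no. 2.

4. Pukhlikov A.V., Birational automorphisms of three-dimensional algebraic
varieties with a pencil of del Pezzo surfaces. Izvestiya: Mathematics
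{\bf 62} (1998), 115--155.

5. Pukhlikov A.V., Birationally rigid Fano fibre spaces. II. arXiv:1407.0687.

6. Pukhlikov A.V., Birational geometry of algebraic varieties, fibred into
Fano double spaces. arXiv:1512.05681.

7. Pukhlikov A.V., Birationally rigid Fano-Mori fibre spaces.
arXiv:2305.16219.

8. Pukhlikov A.V., Birational geometry of Fano double spaces of index two.
arXiv:0812.3863.

9. Pukhlikov A.V., Birational geometry of Fano hypersurfaces of index two.
arXiv:1310.2572.

10. Pukhlikov A.V., Birational automorphisms of Fano hypersurfaces. Invent.
Math. {\bf 134} (1998), 401--426.

11. Birkar C., Cascini P., Hacon C.D. and McKernan J., Existence of minimal
models for varieties of log general type. J. Amer. Math. Soc. {\bf 23} (2010),
405--468.

12. Koll\'ar J. et al., Flips and Abundance for Algebraic Threefolds.
Ast\'erisque {\bf 211}.

13. Fujino O. and Hashizume K., Adjunction and inversion of adjunction.
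arXiv:2105.14531.

14. Takagi S., Formulas for multiplier ideals on singular varieties. Amer. J.
Math. {\bf 128} (2006), 1345--1362.

15. Jow S.-Y. and Miller E., Multiplier ideals of sums via cellular
resolutions. arXiv:math/0703299.

16. Demailly J.-P. and Koll\'ar J., Semi-continuity of complex singularity
exponents and K\"ahler--Einstein metrics on Fano orbifolds. Ann. Sci. \'Ecole
Norm. Sup. {\bf 34} (2001), 525--556.

17. Birkar C., Anti-pluricanonical systems on Fano varieties. Ann. of Math.
{\bf 190} (2019), 345--463.

18. Birkar C., Singularities of linear systems and boundedness of Fano
varieties. Ann. of Math. {\bf 193} (2021), 347--405.

19. Birkar C., Singularities on Fano fibrations and beyond. arXiv:2305.18770.

20. Hacon C.D., McKernan J. and Xu C., On the birational automorphisms of
varieties of general type. Ann. of Math. {\bf 177} (2013), 1077--1111.

21. Abramovich D., Denef J. and Karu K., Weak toroidalization over non-closed
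fields. arXiv:1010.6171.

22. Kato K., Toric singularities. Amer. J. Math. {\bf 116} (1994), 1073--1099.

23. Berndtsson B. and P\u aun M., Bergman kernels and the pseudoeffectivity of
relative canonical bundles. Duke Math. J. {\bf 145} (2008), 341--378.

24. Boucksom S., Demailly J.-P., P\u aun M. and Peternell T., The
pseudo-effective cone of a compact K\"ahler manifold and varieties of negative
Kodaira dimension. J. Algebraic Geom. {\bf 22} (2013), 201--248.

}

\end{document}
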